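\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{defi}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dt}{\partial_t}
\newcommand{\ball}{\mathcal{B}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\out}{\mathrm{out}}
\newcommand{\Def}{\mathfrak{D}}
\newcommand{\YMH}{$\mathrm{(YMH)}_\eps$}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Dynamics of monopoles for the Yang--Mills--Higgs equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the $SU(2)$ Yang--Mills--Higgs equations in three space
dimensions, with or without damping, in the regime where finitely many
monopoles and antimonopoles are far apart and move slowly. For
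well-prepared data we prove that, until the first collision, they obey
Newton's law. The force is Coulomb's for every positive Higgs coupling,
and Manton's in the Prasad--Sommerfield limit.

\medskip
\noindent\emph{2020 Mathematics Subject Classification:} 35B25, 35L70,
35Q51, 70S15.\\
\emph{Keywords:} Yang--Mills--Higgs equations, monopole dynamics,
renormalized energy.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the motion of magnetic monopoles for the $SU(2)$
Yang--Mills--Higgs equations on $\R^3$. In the temporal gauge these read
\begin{equation*}
\left\{\begin{aligned}
&\eps(\kappa\dt^2+\delta\dt)A_k=D_iF_{ik}-\Phi\times D_k\Phi,\\
&\eps(\kappa\dt^2+\delta\dt)\Phi=D_iD_i\Phi-\lambda(|\Phi|^2-\eps^{-2})\Phi,\\
&D_i\dt A_i+\Phi\times\dt\Phi=0.
\end{aligned}\right.\tag*{\YMH}
\end{equation*}
We identify $\mathfrak{su}(2)$ with $(\R^3,\times)$. The unknown is
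$u=(A,\Phi)$, and
\[
D_i=\partial_i+A_i\times,\quad
F_{ik}=\partial_iA_k-\partial_kA_i+A_i\times A_k,\quad
B=(F_{23},F_{31},F_{12}).
\]
The last equation is Gauss's law. The constants $\lambda,\kappa,\delta\ge0$
are fixed, with $\kappa+\delta>0$, and $\eps$ tends to zero. The associated
energy is
\[
E_\eps(u)=\int_{\R^3}e(u),\qquad
e(u)=\frac{|B|^2+|D\Phi|^2}{2}+V,\qquad
V=\frac\lambda4(|\Phi|^2-\eps^{-2})^2 .
\]
For $\delta=0$, \YMH{} is the Lorentz invariant system with unit vacuum,
observed at distances of order $\eps^{-1}$ and times of order
$\eps^{-3/2}$. For $\kappa=0$ it is the gradient flow of $E_\eps$.

Monopoles are solitons of this system, found by 't~Hooft \cite{tH} and
Polyakov \cite{Po}. In our variables their size is of order $\eps$ and
their energy of order $\eps^{-1}$. For $\lambda>0$, distant monopoles are
expected to move as point particles under the Coulomb force. For
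$\lambda=0$ the Higgs field is massless and adds a long range attraction.
Manton \cite{Ma} found by formal asymptotics that the total force then
vanishes between like charges and is doubled between opposite charges; see
also \cite{MS}. To our knowledge, it has not been proved, for any
$\lambda$, that solutions follow these laws. Theorem \ref{thm:main}
establishes them for all $\lambda\ge0$.

The closest dynamical result is due to Stuart \cite{St}, who justified the
geodesic approximation for slow solutions near the moduli space of
Bogomolny monopoles. All charges have the same sign there, and there is no
static force to leading order. On the static side, Taubes \cite{T1} used
the attraction between a monopole and an antimonopole to construct a
non-minimal critical point for $\lambda=0$. The limit $\eps\to0$ has
recently been studied by Parise, Pigati and Stern \cite{PPS}, Cheng, Fadel
and Lara \cite{CFL} and Badran \cite{Ba}. These works describe how the
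leading order of the energy concentrates, whereas the forces are carried
by the next order. For vortices in the plane, motion laws for wave
equations were obtained in \cite{J,L,GS}.

Our argument follows Miot's derivation of the vortex law for the complex
Ginzburg--Landau equation \cite{Mi}, which builds on \cite{CJ,LX,BJS}. She
adds two evolution identities, with test functions that are affine near
the vortices and are matched so that the uncontrolled core terms cancel.
What remains is a stress evaluated away from the cores, and it is
controlled by the excess energy. A sharp lower bound on the dissipation
then closes a Gronwall inequality. We apply this scheme to the momentum
and the energy density.

The main new ingredient is the coercivity of the excess energy (Theorem
\ref{thm:coerc}). It has to hold up to a fraction $o(\eps)$ of the rest
mass, for fields that are controlled only in the energy norm. Our proof
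uses no information on the linearized equations.

\subsection{Renormalized energy and Cauchy problem}

A configuration $u$ is \emph{admissible} if it is smooth,
$E_\eps(u)<\infty$ and $\eps^{-1}-|\Phi|\in L^6$. We define its magnetic
field $H$ and its charge density $Q$ by
\[
\rho=\max\Big(|\Phi|,\frac1{2\eps}\Big),\quad \Theta=\frac\Phi\rho,\quad
H=\la B,\Theta\ra,\quad Q(u)=\frac{\dive H}{4\pi}.
\]
The \emph{total charge} is $\lim_{R\to\infty}\int\zeta(x/R)Q(u)$, where
$\zeta\in C_c^\infty$ equals $1$ near the origin. It is an integer (Lemma
\ref{lem:charge}). The \emph{mass} of a monopole is
\[
m=\inf\{E_1(u):\ u\text{ admissible, of total charge }\pm1\}.
\]
We set $\sigma=1$ if $\lambda=0$ and $\sigma=0$ if $\lambda>0$. For
distinct points $a_1,\dots,a_l\in\R^3$ and charges $d_j=\pm1$, the
renormalized energy is
\[
W(a)=4\pi\sum_{j<k}\frac{d_jd_k-\sigma}{|a_j-a_k|}.
\]

\begin{thm}\label{thm:static}
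If $u_\eps$ are admissible and $Q(u_\eps)\to\sum d_j\delta_{a_j}$ in
$\mathcal D'(\R^3)$, then
\[
\liminf_{\eps\to0}\Big(E_\eps(u_\eps)-\frac{lm}\eps\Big)\ge W(a).
\]
Moreover, there is such a family for which $E_\eps(u_\eps)-lm/\eps\to W(a)$.
\end{thm}

For a time dependent configuration we write $U=\dt u$ and
$w_k=(F_{k1},F_{k2},F_{k3},D_k\Phi)$. The momentum density and the total
energy are
\[
p_k=-\eps\la U,w_k\ra,\qquad
\tilde e=e(u)+\frac{\kappa\eps}2|U|^2,\qquad
\mathcal E_\eps=\int_{\R^3}\tilde e .
\]
By a \emph{solution} on $[0,T]$ we mean a smooth solution of \YMH{} which
is admissible at each time, with $\mathcal E_\eps$ bounded and
$U\in L^2([0,T]\times\R^3)$. For $\delta=0$, global existence is the
theorem of Eardley and Moncrief \cite{EM}, whose estimates are localized
in light cones; see \cite{BO} for data with magnetic charge. For the
gradient flow see \cite{Ha}. We do not use these results or add to them.
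Theorem \ref{thm:main} applies to any solution in the above sense.

\subsection{Statement of the result}

\begin{defi}
Let $a_1,\dots,a_l$ be distinct, $d_j=\pm1$ and $v_j\in\R^3$. A family
$(u_\eps,U_\eps)$, with $u_\eps$ admissible, is well-prepared with respect
to $(a_j,v_j,d_j)$ if, as $\eps\to0$,
\begin{gather}
Q(u_\eps)\to\sum d_j\delta_{a_j}\quad\text{in }\mathcal D'(\R^3),
\tag{WP$_1$}\label{WP1}\\
\kappa p\to\kappa m\sum v_j\delta_{a_j}\quad\text{in }\mathcal D'(\R^3),
\tag{WP$_2$}\label{WP2}\\
\mathcal E_\eps-\frac{lm}\eps\to W(a)+\frac{\kappa m}2\sum|v_j|^2.
\tag{WP$_3$}\label{WP3}
\end{gather}
\end{defi}

When $\kappa=0$, neither $U_\eps$ nor $v_j$ plays a role. In the Appendix
we construct, for every $(a_j,v_j,d_j)$, smooth well-prepared data that
satisfy Gauss's law.

\begin{thm}\label{thm:main}
Let $d_j=\pm1$ and let $a(t)=(a_1(t),\dots,a_l(t))$ solve
\begin{equation}\label{ode}
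m(\kappa\ddot a_j+\delta\dot a_j)=-\nabla_{a_j}W(a)
=4\pi\sum_{k\ne j}(d_jd_k-\sigma)\frac{a_j-a_k}{|a_j-a_k|^3}
\end{equation}
on $[0,T]$, without collision. Let $u_\eps$ be solutions of \YMH{} on
$[0,T]$ whose initial data are well-prepared with respect to
$(a_j(0),\dot a_j(0),d_j)$. Then, for every $t\in[0,T]$, the family
$(u_\eps(t),\dt u_\eps(t))$ is well-prepared with respect to
$(a_j(t),\dot a_j(t),d_j)$, and
$\eps e(u_\eps(t))\rightharpoonup m\sum\delta_{a_j(t)}$.
\end{thm}

For example, when $\delta=0$ a monopole and an antimonopole can follow a
Kepler ellipse for any prescribed number of revolutions without
annihilating.

If $\lambda=0$, then $m=4\pi$, and the infimum is attained by the explicit
Prasad--Sommerfield monopole \cite{PS}. If $\lambda>0$, the theorem
concerns monopoles of least energy. It neither assumes nor proves that
these are spherically symmetric. It says nothing about collisions.

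\section{Evolution formula for $u_\eps$}

\subsection{Notations}

Balls are denoted by $\ball(x,r)$, and $E_\eps(u;\Omega)=\int_\Omega e(u)$.
On a sphere, $\nu$ is the normal pointing out of the ball. The stress
tensor is
\[
S_{ik}=\la w_i,w_k\ra-\delta_{ik}e(u).
\]
It is the sum of $-V\,\mathrm{Id}$ and a quadratic form in $(B,D\Phi)$. If
$B=X\mathsf n$ and $D\Phi=Y\mathsf n$, with $X,Y\in\R^3$ and $\mathsf n$ a
unit element of $\mathfrak{su}(2)$, this quadratic form is
\[
\mathcal S(X,Y)=\tfrac12|X|^2\mathrm{Id}-X\otimes X
+Y\otimes Y-\tfrac12|Y|^2\mathrm{Id}.
\]
For distinct points $b_j$, the reference fields are
\[
H_*=\sum_jd_j\frac{x-b_j}{|x-b_j|^3},\qquad
G_*=\sigma\sum_j\frac{x-b_j}{|x-b_j|^3}.
\]
We measure the distance of $u$ to them by
\[
\Def(u,b)=|B-H_*\Theta|^2+|D\Phi-G_*\Theta|^2+V .
\]
Since $|\Theta|=1$ where $|\Phi|\ge1/(2\eps)$ and $\nabla\rho=0$
elsewhere, we have almost everywhere
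\begin{equation}\label{polar}
|D\Phi|^2=|\nabla\rho|^2+\rho^2|D\Theta|^2 .
\end{equation}

\subsection{Evolution formulae involving the momentum and the energy
density}

Let $u$ be a solution. Differentiating $\tilde e$ gives
\begin{equation}\label{locenergy}
\dt\tilde e+\eps^{-1}\dive p=-\delta\eps|U|^2 .
\end{equation}
We integrate against a cut-off of a large ball and let its radius tend to
infinity. This yields
\begin{equation}\label{globenergy}
\mathcal E_\eps(t)+\delta\int_0^tK_\eps=\mathcal E_\eps(0),
\qquad K_\eps=\eps\int_{\R^3}|U|^2 .
\end{equation}
Next, the Bianchi identity and the first two equations give
$\partial_iS_{ki}=\eps\la\kappa\dt U+\delta U,w_k\ra$. Gauss's law gives
$\la U,\dt w_k\ra=\frac12\partial_k|U|^2-\partial_i\la\dt A_i,\dt A_k\ra$.
Hence
\begin{equation}\label{locmomentum}
\kappa\dt p_k+\delta p_k=-\partial_i(S_{ki}+\kappa\eps Z_{ki}),
\end{equation}
where $Z_{ki}=\frac12\delta_{ki}|U|^2-\la\dt A_k,\dt A_i\ra$.

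We test \eqref{locenergy} with $\delta\eps\varphi$ and \eqref{locmomentum}
with $\nabla\varphi$. In the sum, the terms $\delta\int p\cdot\nabla\varphi$
cancel, and we obtain the following analogue of
\cite[Proposition 1]{Mi}.

\begin{prop}\label{prop:evolution}
For every smooth $\varphi(t,x)$ with compact support in $x$,
\begin{equation}\label{evolution}
\frac d{dt}\int(\kappa\,p\cdot\nabla\varphi+\delta\eps\,\tilde e\,\varphi)
=\int(S+\kappa\eps Z):\nabla^2\varphi+\mathcal R_\eps,
\end{equation}
where
\[
\mathcal R_\eps=\int(\kappa\,p\cdot\nabla\dt\varphi
+\delta\eps\,\tilde e\,\dt\varphi)-\delta^2\eps^2\int|U|^2\varphi .
\]
\end{prop}

If $\varphi$ is affine near the monopoles, the stress is only evaluated
where it should be close to $\mathcal S(H_*,G_*)$. For such $\varphi$,
\begin{equation}\label{force}
\int\mathcal S(H_*,G_*):\nabla^2\varphi
=-\sum_j\nabla\varphi(b_j)\cdot\nabla_{b_j}W(b).
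\end{equation}
Indeed, $\mathcal S(H_*,G_*)$ is divergence free away from the $b_j$, so
the left-hand side is a sum of fluxes through small spheres. On the sphere
around $b_j$, the part that is quadratic in the field of $b_j$ integrates
to zero by symmetry. The cross terms converge to
\[
4\pi\nabla\varphi(b_j)\cdot\sum_{k\ne j}(d_jd_k-\sigma)
\frac{b_j-b_k}{|b_j-b_k|^3}.
\]
Inserting $p\approx m\sum\dot b_j\delta_{b_j}$ and
$\eps\tilde e\approx m\sum\delta_{b_j}$ in \eqref{evolution} thus leads
formally to \eqref{ode}. Sections \ref{sec:core} and \ref{sec:coerc}
provide the static estimates which justify this.

\section{Some results on the energy of a monopole}\label{sec:core}

The change of variables $u\mapsto\eps u(\eps\,\cdot)$ turns $\eps E_\eps$
into $E=E_1$. We call the new variables \emph{microscopic}. In the first
two subsections we take $\eps=1$ and consider an admissible $u$ with
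$E(u)\le\Lambda$. Constants depend only on $\Lambda$ and $\lambda$. By the
inequalities of Kato and Sobolev, $\|1-|\Phi|\|_{L^6}\le C$.

\subsection{The topological charge}

The Higgs field may vanish far from the monopoles at a negligible cost in
energy. We therefore regularize it by a linear covariant equation, an idea
that goes back to Taubes \cite{T2}. Let $\Psi=\Theta+\xi$, where $\xi$
minimizes $\int|D(\Theta+\xi)|^2+|\xi|^2$. Then
\begin{equation}\label{Psi}
-D_iD_i\Psi+\Psi=\Theta ,
\end{equation}
so $\Psi\in W^{3,q}_{\rm loc}$ for all $q<\infty$. Testing \eqref{Psi}
with $(|\Psi|-1)_+\Psi/|\Psi|$ shows that $|\Psi|\le1$. The energy of the
massive components of the field is measured by
\[
y=|B\times\Psi|^2+|D\Phi|^2-\sigma|\nabla\rho|^2+2V,\qquad
y^\sharp(x)=\int e^{-|x-z|/2}y(z)\,dz .
\]
By \eqref{polar}, $\rho^2|D\Theta|^2\le y\le2e(u)$. Given $L$, we say that
$x$ is \emph{good} if $E(u;\ball(x,L))\le1/L$. The other points are
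covered by at most $\Lambda L$ balls of radius $2L$.

\begin{lemma}\label{lem:reg}
There is $L=L(\Lambda,\lambda)$ with the following property. If $x$ is
good, then $|\Psi|\ge1/2$ on $\ball(x,1)$, and $n=\Psi/|\Psi|$ satisfies
\begin{equation}\label{reg}
\|Dn\|_{L^6(\ball(x,1))}^2+\|n-\Theta\|_{L^6(\ball(x,1))}^2
\le Cy^\sharp(x).
\end{equation}
\end{lemma}

\begin{proof}
Testing \eqref{Psi} with $e^{-|x-z|/2}\xi(z)$ gives
\[
\int e^{-|x-z|/2}(|D\Psi|^2+|\xi|^2)\,dz\le Cy^\sharp(x).
\]
Let $\eta$ be a cut-off supported in $\ball(x,2)$ and equal to $1$ on
$\ball(x,1)$. We integrate by parts twice and use
$[D_i,D_k]=F_{ik}\times$ and $D_iD_i\Psi=\xi$, to find
\[
\int\eta^2|D^2\Psi|^2\le
C\int_{\ball(x,2)}(|\xi|^2+|D\Psi|^2+|B\times\Psi|^2)
+C\int\eta^2|B||D\Psi|^2 .
\]
The last integral is at most
$\|B\|_{L^2}\|\eta D\Psi\|_{L^2}^{1/2}\|\eta D\Psi\|_{L^6}^{3/2}$, and it
is absorbed by the inequalities of Kato, Sobolev and Young. Thus, for
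every $x$,
\begin{equation}\label{reg0}
\|D\Psi\|_{L^6(\ball(x,1))}^2+\|\xi\|_{L^6(\ball(x,1))}^2\le Cy^\sharp(x).
\end{equation}

Now let $x$ be good, so that $y^\sharp(x)\le C/L$. In the inequality
$|1-|\Phi||\le C|\cdot|^{-2}*|D\Phi|$ we split $D\Phi$ into its parts
inside and outside $\ball(x,L)$. This gives
$\|1-|\Phi|\|_{L^6(\ball(x,1))}\le CL^{-1/2}$. For large $L$, therefore,
$|\Theta|=1$ on at least half of $\ball(x,1)$. By \eqref{reg0}, $|\Psi|$
is close to $1$ at some point of this ball, and by Morrey's inequality its
oscillation there is small. Hence $|\Psi|\ge1/2$ and $|Dn|\le2|D\Psi|$.

Finally, $|n-\Theta|\le(1-|\Theta|)+2|\xi|$. The function $1-|\Theta|$
vanishes on half of the ball, so its $L^6$ norm is at most
$C\|D\Theta\|_{L^2(\ball(x,1))}$.
\end{proof}

We fix this $L$. Near good points we define 't~Hooft's field
$\beta=(\mathsf f_{23},\mathsf f_{31},\mathsf f_{12})$ \cite{tH} by
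\begin{align*}
\mathsf f_{ik}&=\la F_{ik},n\ra-\la n,D_in\times D_kn\ra\\
&=\partial_i\la A_k,n\ra-\partial_k\la A_i,n\ra
-\la n,\partial_in\times\partial_kn\ra .
\end{align*}
The second expression shows that $\dive\beta=0$, and that the flux of
$\beta$ through a sphere of good points lies in $4\pi\mathbb Z$.

\begin{lemma}\label{lem:charge}
Suppose that all points outside the balls $\ball(c_i,r_1)$, $1\le i\le I$,
are good, and that the balls $\ball(c_i,2r_1)$ are disjoint. Let
$4\pi k_i$ be the flux of $\beta$ out of $\ball(c_i,r_1)$. Then, for
$\varphi\in C_c^1(\R^3)$,
\begin{equation}\label{charge}
\Big|\int\varphi\,Q(u)-\sum k_i\varphi(c_i)\Big|
\le C(I,r_1)\|\nabla\varphi\|_\infty .
\end{equation}
In particular, the total charge is $k=\sum k_i$. Moreover,
$E(u)\ge4\pi|k|$ and $4\pi\le m<8\pi$.
\end{lemma}

\begin{proof}
We modify $\varphi$ in $\ball(c_i,2r_1)$ so that it equals $\varphi(c_i)$
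on $\ball(c_i,r_1)$. Since $\|H\|_{L^2}\le C$, this changes
$\int\nabla\varphi\cdot H$ by at most $C(I,r_1)\|\nabla\varphi\|_\infty$.
On the good set, $|H-\beta|\le|B||n-\Theta|+C|Dn|^2$, whose integral is
bounded by \eqref{reg}. The divergence theorem for $\beta$ now gives
\eqref{charge}.

The bound $E\ge4\pi|k|$ is Bogomolny's \cite{Bo}. We have
$e(u)\ge|\la B,D\Phi\ra|=|\dive(\rho H)|$. With $\zeta_R=\zeta(\cdot/R)$,
\[
\Big|\int(\rho-1)H\cdot\nabla\zeta_R\Big|
\le\|\nabla\zeta_R\|_{L^3}\|\rho-1\|_{L^6}
\|B\|_{L^2(\operatorname{supp}\nabla\zeta_R)}\to0 ,
\]
so that $\int\zeta_R\dive(\rho H)\to4\pi k$.

The bound extends to configurations for which $A$ and $\Phi$ are locally
bounded and $dA$ and $\nabla\Phi$ are locally square integrable. Indeed,
mollification on a locally finite cover, with rapidly decreasing errors,
changes the energy arbitrarily little and preserves the total charge. For
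the same reason such configurations may be used to estimate $m$.

As in \cite{KZ}, take $\Phi=x/|x|$ and
$A_i=-(1-\mathsf k(|x|))\Phi\times\partial_i\Phi$. With
$\mathsf k(r)=e^{-r/2}$, the energy is
\[
4\pi\int_0^\infty\Big(\mathsf k'^2+\mathsf k^2
+\frac{(1-\mathsf k^2)^2}{2r^2}\Big)dr
=4\pi\Big(\frac54+\log2\Big)<8\pi .\qedhere
\]
\end{proof}

We set $m_0=0$, $m_{\pm1}=m$, and $m_k=4\pi|k|$ for $|k|\ge2$. Then every
configuration of total charge $k$ has energy at least $m_k$, and $m_k>m$
for $|k|\ge2$.

If $\lambda=0$, then $m=4\pi$ by \cite{PS}. In this case the dilation
$u\mapsto tu(t\,\cdot)$ multiplies both the energy and the value of
$|\Phi|$ at infinity by $t$.

\subsection{Abelian extension}

To compare the energy in a ball with $m_k$, we extend the field outside
the ball. This is a gauge-theoretic form of the comparison argument of
\cite{BBH}.

Let $s$ be large, and assume that all $x$ with $s/2\le|x-c|\le3s$ are
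good. Write $\ball=\ball(c,s)$ and
$\mathcal A=\ball(c,2s)\setminus\ball$. Let $f$ and $g$ be the harmonic
functions outside $\ball$ that vanish at infinity, and $\theta$ the
constant, determined by
\begin{equation}\label{fg}
-\partial_\nu f=\beta\cdot\nu,\quad g=1-\rho-\theta
\quad\text{on }\partial\ball,\qquad
-\int_{\partial\ball}\partial_\nu g=4\pi .
\end{equation}
Thus $\theta+1/s$ is the mean of $1-\rho$ on $\partial\ball$, and radial
integration gives $|\theta|\le Cs^{-1/2}$. In $L^2(\R^3\setminus\ball)$ we
have
\begin{equation}\label{fgbound}
\|\nabla f\|\le C\|\beta\|_{L^2(\mathcal A)},\qquad
\|\nabla g\|\le C\big(\|\nabla\rho\|_{L^2(\mathcal A)}+s^{-1/2}\big).
\end{equation}
The second bound is the trace inequality. For the first, write
\[
\|\nabla f\|^2=\int_{\partial\ball}f\beta\cdot\nu
=-\int_{\mathcal A}\beta\cdot\nabla(\eta f),
\]
with $\eta$ a cut-off, and use Hardy's inequality.

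\begin{lemma}\label{lem:ext}
Let $4\pi k$ be the flux of $\beta$ out of $\ball$. There is a
configuration $\tilde u$ of total charge $k$, equal to $u$ on
$\ball(c,s-1)$, with the following properties. Outside $\ball$,
\[
\tilde B=-\nabla f\,\tilde n,\qquad
\tilde\Phi=(1-\sigma\theta-\sigma g)\tilde n,
\]
where $\tilde n$ is a covariantly constant unit section. Moreover,
\begin{equation}\label{ext}
\begin{split}
m_k(1-\sigma\theta)\le E(\tilde u)\le{}&E(u;\ball)
+\tfrac12\|\nabla f\|^2+\tfrac\sigma2\|\nabla g\|^2\\
&+C\int e^{-||z-c|-s|/4}y(z)\,dz .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be radial, equal to $0$ for $|x-c|\le s-1$ and to $1$ for
$|x-c|=s$, with $0\le\chi\le1$ and $|\nabla\chi|^2\le C\chi(1-\chi)$. Put
$\tau=n-\Theta$ and $N=\Theta+\chi\tau$. In $\ball$ we define
\[
\tilde A=A-\chi\,n\times Dn,\qquad
\tilde\Phi=\big(\rho+(1-\sigma)\chi(1-\rho)\big)N .
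\]
Denoting by $F^\perp$ the part of $F$ orthogonal to $n$, we compute
\[
\tilde F_{ik}=F_{ik}-\chi F^\perp_{ik}-(2\chi-\chi^2)D_in\times D_kn
-n\times(\partial_i\chi D_kn-\partial_k\chi D_in).
\]
The third term is parallel to $n$, and the second and fourth are
orthogonal to it. Therefore
\[
|\tilde B|^2\le|B|^2+C(y+|Dn|^2+|B||Dn|^2+|Dn|^4).
\]

For the Higgs field, note that $|N|\le1$, $1-|N|\le|\tau|$ and
$|\tilde DN|\le C(|D\Theta|+|Dn|+|\tau|)$. Set
$\mathsf r=y+\rho^2(|Dn|^2+|\tau|^2)$. If $\lambda>0$, then
$|\nabla\rho|^2+(\rho^2-1)^2\le Cy$, and it follows directly that
$|\tilde D\tilde\Phi|^2+V(\tilde\Phi)\le C\mathsf r$. If $\lambda=0$, we
write
\[
|\tilde D\tilde\Phi|^2=|\nabla\rho|^2|N|^2
+\rho\nabla\rho\cdot\nabla|N|^2+\rho^2|\tilde DN|^2 .
\]
Where $\nabla\rho\ne0$ we have $|\Theta|=1$, so that
$|N|^2=1-\chi(1-\chi)|\tau|^2$ and
\[
|\nabla|N|^2|\le C\sqrt{\chi(1-\chi)}\,|\tau|(|\tau|+|D\tau|).
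\]
Young's inequality then gives
$|\tilde D\tilde\Phi|^2\le|\nabla\rho|^2+C\mathsf r$.

We cover the shell $s-1<|x-c|<s$ by unit balls. On each of them $\rho$ is
bounded in $L^6$ and $B$ in $L^2$. By \eqref{reg} and H\"older's
inequality, $E(\tilde u;\ball)-E(u;\ball)$ is at most the last term of
\eqref{ext}.

On $\partial\ball$ we have $\tilde Dn=0$ and $\tilde B=\beta n$. We pull
back the connection and $n$ from $\partial\ball$ to the exterior by radial
projection, which defines $\tilde n$. The resulting curvature and the
desired one are closed abelian two-forms, and they have the same
restriction to $\partial\ball$. Integrating their difference along rays
gives a primitive $\alpha$ that vanishes on $\partial\ball$. We add
$\alpha\tilde n$ to the connection, and define $\tilde\Phi$ as in the
statement.

Across $\partial\ball$, both $\tilde\Phi$ and the tangential part of
$\tilde A$ are continuous. So $\tilde u$ has the regularity allowed in the
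proof of Lemma \ref{lem:charge}, and its energy outside $\ball$ is
$\frac12\|\nabla f\|^2+\frac\sigma2\|\nabla g\|^2$. The lower bound in
\eqref{ext} holds by the definition of $m_k$, after a dilation if
$\lambda=0$.
\end{proof}

\subsection{Concentration}

We return to the original variables.

\begin{lemma}\label{lem:conc}
Let $u_\eps$ be admissible, with $\eps E_\eps(u_\eps)\le\Lambda$. Along a
subsequence there are integers $k_i$ and disjoint balls
$\ball(c^i_\eps,s_\eps)$, $1\le i\le I$, with
$\eps\ll s_\eps\le\sqrt\eps/8$, such that
\[
\Big|\int\varphi\,Q(u_\eps)-\sum k_i\varphi(c^i_\eps)\Big|
\le C\eps\|\nabla\varphi\|_\infty
\qquad\text{for all }\varphi\in C_c^1(\R^3)
\]
and
\[
\liminf_{\eps\to0}\eps E_\eps(u_\eps;\ball(c^i_\eps,s_\eps))\ge m_{k_i}.
\]
\end{lemma}

\begin{proof}
We work in microscopic variables. The points which are not good are
covered by a bounded number of balls of radius $2L$. Along a subsequence
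we can group them into balls $\ball(c_i,r_1)$ of fixed radius whose mutual
distances tend to infinity. The fluxes $4\pi k_i$ are bounded by
\eqref{reg}, so we may take them constant. The first assertion is then
\eqref{charge}.

By the pigeonhole principle over dyadic scales, we find $s\to\infty$,
small compared with $\eps^{-1/2}$ and with the mutual distances, such that
the energy in each annulus $s/4<|x-c_i|<4s$ tends to zero. By \eqref{reg}
and \eqref{fgbound}, $\theta$ and the last three terms in \eqref{ext} tend
to zero. This proves the second assertion, with $s_\eps=\eps s$.
\end{proof}

\begin{coro}\label{cor:conc}
Assume that $\eps E_\eps(u_\eps)\le lm+o(1)$. Let
$\ball_1,\dots,\ball_l$ be disjoint closed balls. Suppose that there are
functions $0\le\zeta_j^\eps\le1$, bounded in $C^1$ and supported in
$\ball_j$, with
\[
\Big|\int\zeta^\eps_jQ(u_\eps)-d_j\Big|\le\frac12 .
\]
Then, along a subsequence, there are points $b_j\in\ball_j$ such that
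\[
Q(u_\eps)\to\sum d_j\delta_{b_j},\qquad
\eps e(u_\eps)\rightharpoonup m\sum\delta_{b_j},\qquad
\eps S(u_\eps)\rightharpoonup0 .
\]
\end{coro}

\begin{proof}
By Lemma \ref{lem:conc}, each $\ball_j$ contains a point $c^i_\eps$ with
$k_id_j>0$. Since $m_k\ge m$ for $k\ne0$, with equality only for $|k|=1$,
these $l$ points use up all the energy. After relabelling, $k_j=d_j$ for
$j\le l$, the other $k_i$ vanish, and
\begin{equation}\label{outside}
\eps E_\eps\Big(u_\eps;\R^3\setminus\bigcup_{j\le l}
\ball(c^j_\eps,s_\eps)\Big)\to0 .
\end{equation}
This gives the first two limits, with $b_j=\lim c^j_\eps$.

For the third, pull back $u_\eps$ by the linear map
$\mathsf L=\mathrm{Id}+tM$, with $M$ a fixed matrix and $t$ small. The
charge of $\mathsf L^*u_\eps$ concentrates at the points
$\mathsf L^{-1}b_j$. For a small ball $\ball$ around $b_j$, Lemma
\ref{lem:conc} therefore gives
\[
m-o(1)\le\eps E_\eps(\mathsf L^*u_\eps;\mathsf L^{-1}\ball)
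=m+t\,\eps\int_\ball S:M+O(t^2)+o(1).
\]
Taking both signs of $t$ and letting $t\to0$, we get
$\eps\int_\ball S\to0$. As $|S|\le Ce(u_\eps)$, the claim follows.
\end{proof}

\section{Coercivity}\label{sec:coerc}

We now show that the excess energy controls the field away from the
monopoles. The result also contains the lower bound in Theorem
\ref{thm:static}, since a subsequence violating its energy hypothesis
satisfies that bound trivially.

\begin{thm}\label{thm:coerc}
Let $u_\eps$ be admissible, with $\eps E_\eps(u_\eps)\le lm+o(1)$ and
$Q(u_\eps)\to\sum d_j\delta_{b_j}$, where the $b_j$ are distinct. Then for
every compact set $\mathcal K\subset\R^3\setminus\{b_1,\dots,b_l\}$,
\[
\int_{\mathcal K}\Def(u_\eps,b)\le
C\Big(E_\eps(u_\eps)-\frac{lm}\eps-W(b)\Big)+o(1),
\]
with a constant $C>0$ that does not depend on $\mathcal K$.
\end{thm}

\begin{proof}
It suffices to argue along subsequences. We use microscopic variables and
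set $R=1/\eps$. Corollary \ref{cor:conc} provides centres $c_j$ with
$c_j/R\to b_j$. Let $\mathsf d(x)=\min_j|x-c_j|$ and $c_{jk}=|c_j-c_k|$.
By \eqref{outside}, the energy in $\{\mathsf d>\sqrt R/8\}$ tends to zero,
and all points of $\{\mathsf d>\sqrt R/4\}$ are good. The flux of $\beta$
around $c_j$ is $4\pi d_j$.

\medskip
\noindent\textbf{Step 1: choice of a radius.} Put
\[
Y(s)=\int_{\{\mathsf d>s\}}y,\qquad
Y_\partial(s)=\int e^{-|\mathsf d-s|/4}y,\qquad
\Gamma(s)=\int\frac{y}{1+e^{(s-\mathsf d)/4}} .
\]
Then $\Gamma\le Y+Y_\partial$ and $Y_\partial\le-16\Gamma'$. Since
$\Gamma\le C$, the function $\log(\Gamma+R^{-2})$ varies by at most
$C\log R$. Hence there is $s\in[\sqrt R,2\sqrt R]$ at which
$-\Gamma'\le CR^{-1/2}\log R\,(\Gamma+R^{-2})$. For this $s$,
\begin{equation}\label{radius}
Y_\partial\le o(1)\,Y+R^{-2}.
\end{equation}

Let $\ball_j=\ball(c_j,s)$ and $\Omega=\R^3\setminus\bigcup\ball_j$. We
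apply Lemma \ref{lem:ext} to each $\ball_j$, and obtain $f_j$, $g_j$,
$\theta_j$ and $\tilde u_j$. By \eqref{fgbound}, $\|\nabla f_j\|$ and
$\|\nabla g_j\|$ tend to zero. The last term of \eqref{ext} is at most
$CY_\partial$.

In $\Omega$ we have $e(u)\ge\frac12(\la B,n\ra^2+\sigma|\nabla\rho|^2+y)$.
Summing \eqref{reg} over unit balls, and using that the energy of each of
them is uniformly $o(1)$, we get
\begin{equation}\label{quartic}
\int_\Omega|B||Dn|^2+|Dn|^4\le o(1)(Y+Y_\partial).
\end{equation}
So we may replace $\la B,n\ra$ by $\beta$. With \eqref{radius}, this gives
\begin{equation}\label{split}
\begin{split}
E(u)\ge{}&\sum_j\Big(E(\tilde u_j)-\tfrac12\|\nabla f_j\|^2
-\tfrac\sigma2\|\nabla g_j\|^2\Big)\\
&+\frac12\int_\Omega(|\beta|^2+\sigma|\nabla\rho|^2)+\frac Y4-CR^{-2}.
\end{split}
\end{equation}

\medskip
\noindent\textbf{Step 2: the exterior problem.} Let $\psi_j$ be one of the
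functions $f_j$, $g_j$, and let $q_j=d_j$ or $q_j=1$ accordingly.
Expansion in spherical harmonics gives, for $|x-c_j|\ge2s$,
\begin{equation}\label{multipole}
\Big|\nabla^i\Big(\psi_j-\frac{q_j}{|x-c_j|}\Big)\Big|
\le\frac{Cs^{3/2}}{|x-c_j|^{2+i}},\qquad i=0,1 .
\end{equation}
In particular, for $k\ne j$, on $\ball(c_j,2s)$ we have
\[
|\nabla\psi_k|\le CR^{-2},\qquad \psi_k=\frac{q_k}{c_{jk}}+O(R^{-5/4}).
\]
The $L^2$ norm of $\nabla\psi_k$ on this ball is $O(R^{-5/4})$. For
$k\ne j$ and $i\ne j$ we claim that
\begin{equation}\label{boundary}
\begin{gathered}
-\int_{\partial\ball_j}\psi_k\partial_\nu\psi_j
=\frac{4\pi q_jq_k}{c_{jk}}+O(R^{-5/4}),\\
\int_{\partial\ball_j}\psi_j\partial_\nu\psi_k=O(R^{-5/4}),\qquad
\int_{\partial\ball_j}\psi_i\partial_\nu\psi_k=O(R^{-5/2}).
\end{gathered}
\end{equation}
For the first formula, apply Green's identity outside $\ball_j$ to
$\psi_j$ and a cut-off of $\psi_k-\psi_k(c_j)$. For the other two, apply
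it inside $\ball_j$. In the second we use the interior harmonic extension
of $\psi_j$, whose Dirichlet integral is at most the exterior one.

It follows from \eqref{boundary} that
\begin{equation}\label{sum}
\frac12\int_\Omega\Big|\nabla\sum\psi_j\Big|^2
=\frac12\sum\|\nabla\psi_j\|^2+4\pi\sum_{j<k}\frac{q_jq_k}{c_{jk}}
+O(R^{-5/4}).
\end{equation}
Set $f=\sum f_j$ and $g=\sum g_j$. The field $\beta+\nabla f$ is
divergence free in $\Omega$, and its normal trace on $\partial\ball_j$ is
$\sum_{i\ne j}\partial_\nu f_i$. By \eqref{boundary},
\[
\int_\Omega(\beta+\nabla f)\cdot\nabla f_k=O(R^{-5/4}).
\]
The function $1-\rho-g$ belongs to $L^6(\Omega)$, and equals
$\theta_j-\sum_{i\ne j}g_i$ on $\partial\ball_j$. Using \eqref{boundary}
again,
\[
\int_\Omega\nabla(1-\rho-g)\cdot\nabla g_k
=4\pi\Big(\theta_k-\sum_{i\ne k}\frac1{c_{ik}}\Big)+O(R^{-5/4}).
\]
We expand the squares in \eqref{split} around $-\nabla f$ and $-\nabla g$,
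and obtain
\begin{equation}\label{expansion}
\begin{split}
E(u)\ge{}&\sum_j\big(E(\tilde u_j)+4\pi\sigma\theta_j\big)+W(c)+\frac Y4\\
&+\frac12\int_\Omega\big(|\beta+\nabla f|^2
+\sigma|\nabla\rho+\nabla g|^2\big)-CR^{-5/4}.
\end{split}
\end{equation}
Since $m=4\pi$ when $\sigma=1$, \eqref{ext} shows that each term of the
first sum is at least $m$. Also, $RW(c)=W(c/R)\to W(b)$.

\medskip
\noindent\textbf{Step 3: conclusion.} Let $H_*$ and $G_*$ now be centred
at the points $Rb_j$. On $R\mathcal K$ we use
$D\Phi=\nabla\rho\,\Theta+\rho D\Theta$ to get
\begin{align*}
\Def\le{}&C\big(|\beta+\nabla f|^2+\sigma|\nabla\rho+\nabla g|^2
+y+|Dn|^4\big)\\
&+C\big(|\nabla f+H_*|^2+|\sigma\nabla g+G_*|^2+|H_*|^2|n-\Theta|^2\big).
\end{align*}
The integral of the first line is controlled by \eqref{quartic} and
\eqref{expansion}. The integral of the second line is $o(1/R)$, by
\eqref{multipole} and \eqref{reg}. Multiplying by $R$ returns us to the
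original variables and ends the proof.
\end{proof}

\section{Convergence to monopole paths}

From now on we are in the setting of Theorem \ref{thm:main}. Fix $r>0$
with $|a_j(t)-a_k(t)|\ge8r$ for all $j\ne k$ and $t\le T$. Choose
$\zeta\in C_c^\infty(\ball(0,r/2))$ with $0\le\zeta\le1=\zeta(0)$, and
$\chi\in C_c^\infty(\ball(0,2r))$ with $\chi=1$ on $\ball(0,r)$.

Let $T_\eps\le T$ be the largest time such that
\begin{equation}\label{stop}
\Big|\int\zeta(x-a_j(t))\,Q(u_\eps(t))-d_j\Big|\le\frac12
\qquad\text{for all $j$ and all }t\le T_\eps .
\end{equation}
These integrals are continuous in $t$, so $T_\eps>0$ for small $\eps$ by
\eqref{WP1}.

With the vector valued test functions
$\varphi_j(t,x)=\chi(x-a_j(t))\,x$, we define the position and the
momentum of the $j$-th monopole by
\[
b_j^\eps=\frac\eps m\int\varphi_j\tilde e,\qquad
P_j^\eps=\int(p\cdot\nabla)\varphi_j .
\]
We also set
\[
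\Sigma_\eps=E_\eps(u_\eps)-\frac{lm}\eps-W(b^\eps),\qquad
K^\out_\eps=\eps\int_{\R^3\setminus\bigcup\ball(a_j,r)}|U|^2 .
\]

\begin{lemma}\label{lem:uniform}
The following hold uniformly for $t\in[0,T_\eps]$.
\begin{enumerate}
\item[(a)] $|b_j^\eps-a_j|\le r/2+o(1)$. The differences
$Q(u_\eps)-\sum d_j\delta_{b_j^\eps}$ and
$\eps e(u_\eps)-m\sum\delta_{b_j^\eps}$ tend to zero in $\mathcal D'$.
\item[(b)] $-o(1)\le\Sigma_\eps\le C$ and
$\kappa K_\eps+\delta\int_0^tK_\eps\le C$. In particular,
$\int_0^{T_\eps}K_\eps\le C$.
\item[(c)] For each $\eta>0$, the integral of $\Def(u_\eps,b^\eps)$ over
$\{|x|\le1/\eta,\ \min_j|x-b_j^\eps|\ge\eta\}$ is at most
$C\Sigma_\eps+o(1)$, with $C$ independent of $\eta$.
\item[(d)] $\sum_j|P_j^\eps|^2\le m(K_\eps-K_\eps^\out)+o(1)K_\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to verify these statements along a subsequence of an
arbitrary sequence $t_\eps\le T_\eps$, which we may assume to converge. By
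\eqref{globenergy} and \eqref{WP3},
\[
E_\eps(u_\eps(t))+\frac\kappa2K_\eps(t)+\delta\int_0^tK_\eps
\le\frac{lm}\eps+C .
\]
In view of \eqref{stop}, Corollary \ref{cor:conc} and Theorem
\ref{thm:coerc} apply to $u_\eps(t_\eps)$, with some points $b_j$. They
give $E_\eps(u_\eps(t_\eps))\ge lm/\eps-C$, and hence the bounds on
$K_\eps$. Consequently $b_j^\eps(t_\eps)\to b_j$, and (a)--(c) follow.

For (d), let $v$ be a unit vector. We have
$|v_kw_k|^2=S(v,v)+e(u_\eps)$, so Corollary \ref{cor:conc} gives
$\eps\int_{\ball(a_j,r)}|v_kw_k|^2\to m$, uniformly in $v$. By (c), the
energy in $\ball(a_j,2r)\setminus\ball(a_j,r)$ is bounded. The
Cauchy--Schwarz inequality now yields
\[
|P_j^\eps|\le(m+o(1))^{1/2}\Big(\eps\int_{\ball(a_j,r)}|U|^2\Big)^{1/2}
+C(\eps K_\eps)^{1/2},
\]
which implies (d).
\end{proof}

Estimate (d) plays the part which the product estimate of Sandier and
Serfaty \cite{SS} plays in \cite{Mi}.

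The functions $\nabla^2\varphi_j$ and $\dt\varphi_j$ are supported in the
annulus $r\le|x-a_j|\le2r$, where the energy is bounded. We deduce from
\eqref{locenergy}, Proposition \ref{prop:evolution} and Lemma
\ref{lem:uniform} that
\begin{gather}
m\dot b_j^\eps=P_j^\eps+o(1),\label{velocity}\\
\frac d{dt}(\kappa P_j^\eps+\delta m\,b_j^\eps)
=\int S:\nabla^2\varphi_j+O(\kappa K_\eps^\out)+o(1).\label{newton}
\end{gather}
In both formulae, $o(1)$ is meant in $L^1(0,T_\eps)$.

By (b) and (d), $P^\eps$ is bounded in $L^2(0,T_\eps)$. We extend $b^\eps$
by a constant after $T_\eps$. Along a subsequence, $T_\eps\to T_0$ and
$b^\eps$ converges uniformly to an $H^1$ path $b$, with $b(0)=a(0)$. If
$\kappa>0$, the first two terms on the right of \eqref{newton} are
bounded. In that case $\dot b$ is Lipschitz on $[0,T_0]$, and
$P^\eps\to m\dot b$ uniformly on $[0,\min(T_\eps,T_0)]$. Moreover,
$\dot b(0)=\dot a(0)$ by \eqref{WP2}.

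Let $\mathcal G$ be the complement in $(0,T_0)\times\R^3$ of the
trajectories of the $b_j$. Let $H_*$ and $G_*$ be centred at the points
$b_j(t)$, and set $G=\la D\Phi,\Theta\ra$.

\begin{prop}\label{prop:weak}
We have $H\rightharpoonup H_*$ and $\sigma G\rightharpoonup G_*$ weakly in
$L^2_{\rm loc}(\mathcal G)$.
\end{prop}

\begin{proof}
The set where $|\Theta|<1$ has measure at most $C\eps^3$ at each time. By
Lemma \ref{lem:uniform}(b) and (c), $H-H_*$ and $\sigma G-G_*$ are
therefore bounded in $L^2_{\rm loc}(\mathcal G)$. As the constant in (c)
is independent of $\eta$, their weak limits belong to
$L^2((0,T_0)\times\R^3)$.

By \eqref{polar} and its analogue in time, $|D\Theta|\le2\eps|D\Phi|$ and
$|\dt\Theta|\le2\eps|U|$. Since $\Theta$ is parallel to $\Phi$, the
Bianchi identity and \YMH{} give
\begin{align*}
\dive H&=\la B_i,D_i\Theta\ra,\\
\partial_i\la F_{ik},\Theta\ra&=\la F_{ik},D_i\Theta\ra
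+\eps(\kappa\dt+\delta)\la\dt A_k,\Theta\ra
-\eps\kappa\la\dt A_k,\dt\Theta\ra .
\end{align*}
The field $G$ is a gradient. If $\lambda=0$, it satisfies
\[
\dive G=\la D_i\Phi,D_i\Theta\ra
+\eps(\kappa\dt+\delta)\la\dt\Phi,\Theta\ra
-\eps\kappa\la\dt\Phi,\dt\Theta\ra .
\]
The energy is locally bounded in $\mathcal G$, and $\sqrt\eps\,U$ is
bounded in $L^2$. So all three right-hand sides tend to zero in
$\mathcal D'(\mathcal G)$.

For almost every $t$, each weak limit is thus a vector field in
$L^2(\R^3)$ whose divergence and curl are supported at finitely many
points. An element of $H^{-1}(\R^3)$ with such a support is zero. Hence
the limit is harmonic and square integrable, and it vanishes.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We compare $b$ with $a$ on $[0,T_0]$ by means of
\[
h(t)=\kappa|\dot b(t)-\dot a(t)|+\int_0^t|\dot b-\dot a| ,
\]
where the first term is omitted if $\kappa=0$. Note that $|b-a|\le h$.

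\begin{lemma}\label{lem:excess}
Uniformly for $t\le\min(T_\eps,T_0)$,
\[
\Sigma_\eps(t)+\frac\kappa2K_\eps^\out(t)\le Ch(t)+o(1).
\]
\end{lemma}

\begin{proof}
Along \eqref{ode}, the quantity
$W(a)+\frac{\kappa m}2|\dot a|^2+\delta m\int_0^t|\dot a|^2$ is constant.
Comparing with \eqref{globenergy} and using \eqref{WP3}, we find
\begin{equation}\label{balance}
\Sigma_\eps+\frac\kappa2K_\eps+\delta\int_0^tK_\eps
=W(a)-W(b^\eps)+\frac{\kappa m}2|\dot a|^2+\delta m\int_0^t|\dot a|^2+o(1).
\end{equation}
By Lemma \ref{lem:uniform}(d),
\begin{equation}\label{kinetic}
K_\eps\ge K_\eps^\out+2P^\eps\cdot\dot a-m|\dot a|^2-o(1)K_\eps .
\end{equation}
Therefore
\[
\Sigma_\eps+\frac\kappa2K_\eps^\out\le W(a)-W(b^\eps)
+\kappa\,\dot a\cdot(m\dot a-P^\eps)
+2\delta\int_0^t\dot a\cdot(m\dot a-P^\eps)+o(1).
\]
The right-hand side converges uniformly, and its limit is at most $Ch(t)$.
\end{proof}

\begin{lemma}\label{lem:stress}
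For $0\le t_1\le t_2<T_0$,
\[
\limsup_{\eps\to0}\Big|\int_{t_1}^{t_2}
\Big(\int S:\nabla^2\varphi_j+\nabla_{b_j}W(b)\Big)dt\Big|
\le C\int_{t_1}^{t_2}h .
\]
\end{lemma}

\begin{proof}
On the support of $\nabla^2\varphi_j$, we expand $S$ around
$(H_*\Theta,G_*\Theta)$:
\begin{align*}
S={}&|\Theta|^2\mathcal S(H_*,G_*)
+\mathcal S'(H_*,G_*)\big(H-|\Theta|^2H_*,\,G-|\Theta|^2G_*\big)\\
&+O\big(\Def(u_\eps,b)\big).
\end{align*}
By \eqref{force}, the first term contributes $-\nabla_{b_j}W(b)$ in the
limit. The second term is linear, and does not involve $G$ when
$\sigma=0$. Its integral in space and time tends to zero by Proposition
\ref{prop:weak}. The third term is bounded by Lemmas
\ref{lem:uniform}(c) and \ref{lem:excess}.
\end{proof}

We now integrate \eqref{newton} over $[t_1,t_2]$ and let $\eps\to0$. Since
$\Sigma_\eps\ge-o(1)$, Lemma \ref{lem:excess} also bounds
$\kappa K^\out_\eps$. Subtracting \eqref{ode}, we find that $z=b-a$
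satisfies
\[
\Big|\big[\kappa\dot z+\delta z\big]_{t_1}^{t_2}\Big|
\le C\int_{t_1}^{t_2}h .
\]
Suppose first that $\kappa>0$. Then $|\dot z|\le h/\kappa$, so
$|\ddot z|\le Ch$ almost everywhere, and $\dot z(0)=0$. If $\kappa=0$, we
get directly $|\dot z|\le Ch$. In both cases $h(t)\le C\int_0^th$, and
Gronwall's lemma shows that $b=a$ on $[0,T_0]$.

By Lemma \ref{lem:uniform}(a), the left-hand side of \eqref{stop} then
tends to zero at $t=T_\eps$. Hence $T_\eps=T$ for small $\eps$. Since the
limit does not depend on the subsequence, the whole family converges. This
proves \eqref{WP1} at time $t$, and the convergence of the energy density.

If $\kappa>0$, then $p$ is bounded in $L^1$, and it tends to zero in
$L^1_{\rm loc}$ away from the points $a_j(t)$. As
$P^\eps_j\to m\dot a_j$, we obtain \eqref{WP2}.

Finally, \eqref{kinetic} gives
\[
\liminf_{\eps\to0}\kappa K_\eps(t)\ge\kappa m|\dot a(t)|^2,\qquad
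\liminf_{\eps\to0}\int_0^tK_\eps\ge m\int_0^t|\dot a|^2,
\]
and we know that $\liminf\Sigma_\eps(t)\ge0$. By \eqref{balance},
$\Sigma_\eps(t)\to0$ and $\kappa K_\eps(t)\to\kappa m|\dot a(t)|^2$. This
is \eqref{WP3}, and Theorem \ref{thm:main} is proved. \qed

\section*{Appendix}

We construct smooth well-prepared data satisfying Gauss's law. This also
completes the proof of Theorem \ref{thm:static}. We use microscopic
variables, with $R=1/\eps$, $c_j=Ra_j$ and $c_{jk}=|c_j-c_k|$, and we set
\[
t_j=1-\sigma\sum_{k\ne j}\frac1{c_{jk}} .
\]

\medskip
\noindent\textbf{Step 1: one monopole.} Take an admissible configuration
of total charge $d_j$ and energy at most $m+R^{-2}$. The sign can be
prescribed, since $\Phi\mapsto-\Phi$ reverses the charge. By Lemma
\ref{lem:conc}, its charge and energy concentrate at a single point, which
we move to the origin.

Inequality \eqref{expansion} with $l=1$ shows that the corresponding
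abelian extension has energy at most $m(1-\sigma\theta)+o(1/R)$. If
$\lambda=0$, we dilate it so that $|\Phi|$ tends to $t_j$ at infinity. We
then translate it to $c_j$.

The result is a configuration $u_j$ with $E(u_j)\le mt_j+o(1/R)$. It is
abelian outside a ball $\ball_j=\ball(c_j,s_j)$, with $s_j$ of order
$\sqrt R$. There its magnetic field is $-\nabla f_j$ and its Higgs modulus
is $t_j-\sigma g_j$. The functions $f_j$ and $g_j$ are as in Step 2 of the
proof of Theorem \ref{thm:coerc}, and $\|\nabla f_j\|+\|\nabla g_j\|\to0$.

\medskip
\noindent\textbf{Step 2: gluing.} Let $\eta_j$ be a cut-off supported in
$\ball(c_j,2s_j)$ and equal to $1$ near $\ball_j$. On $\ball(c_j,2s_j)$,
choose $\alpha_j$ with $\curl\alpha_j=\sum_{k\ne j}\nabla f_k$ and
$|\alpha_j|\le Cs_jR^{-2}$. Outside $\bigcup\ball_j$ we prescribe the
magnetic field and the Higgs modulus
\begin{gather*}
-\sum_k\nabla f_k+\sum_j\curl(\eta_j\alpha_j),\\
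1-\sigma\sum_kg_k-\sum_j\eta_j\Big(1-t_j-\sigma\sum_{k\ne j}g_k\Big).
\end{gather*}
Near $\partial\ball_j$ these agree with the fields of $u_j$. The magnetic
field is divergence free and its fluxes lie in $4\pi\mathbb Z$, so it is
the curvature of an abelian connection. As spheres are simply connected,
this connection is gauge equivalent to that of $u_j$ near
$\partial\ball_j$. Gluing gives a configuration $u$ on a bundle over
$\R^3$, and every such bundle is trivial.

The terms containing $\eta_j$ change the magnetic field and the gradient
of the modulus by $O(1/R)$ in $L^2$. They therefore change the energy by
$o(1/R)$. By \eqref{sum},
\[
E(u)\le m\sum_jt_j+4\pi\sum_{j<k}\frac{d_jd_k+\sigma}{c_{jk}}+o(1/R)
=lm+\frac{W(a)+o(1)}R .
\]
After mollification, $u$ is admissible. It satisfies \eqref{WP1}: outside
the $\ball_j$ its magnetic field is the one prescribed above, and
$R^{-1}\int_{\ball_j}|H|\le CR^{-1/4}$. Together with the lower bound
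already proved, this gives Theorem \ref{thm:static}.

\medskip
\noindent\textbf{Step 3: velocities.} Assume that $\kappa>0$. Let
$\chi_j(x)=\chi(x/R-a_j)$, where $\chi$ is a cut-off of a small ball, and
set $X=\sum\chi_jv_j$ and $w=X_kw_k$. By Corollary \ref{cor:conc}, the
choice $U=-w$, rescaled to the original variables, satisfies \eqref{WP2}
and \eqref{WP3}. These properties persist if $w$ is changed by $o(1)$ in
$L^2$.

Gauss's law says that $U$ is orthogonal to
$\mathsf G\omega=(D\omega,\Phi\times\omega)$ for every
$\omega\in C_c^\infty$. We thus subtract from $w$ its orthogonal
projection on the closure of these vectors. The projection is smooth, by
elliptic regularity. It remains to show that it tends to zero.

Let $\|\mathsf G\omega\|_{L^2}\le1$, so that $\|\omega\|_{L^6}\le C$, and
put $u^t=(A+tX\omega,\Phi)$. Since $\omega\times\omega=0$, the energy of
$u^t$ is a quadratic polynomial in $t$. Using $\|\nabla X\|_{L^3}\le C$,
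we find
\[
E(u^t)=E(u)-t\la w,\mathsf G\omega\ra_{L^2}
+t\int\la F_{ik},\omega\ra\partial_iX_k+O(t^2).
\]
The energy of $u$ on the support of $\nabla\chi_j$ tends to zero, so the
last integral is $o(1)$. For the same reason, an integration by parts
gives
\[
\Big|\int\chi_j\big(Q(u^t)-Q(u)\big)\Big|
\le C|t|\,\|\nabla\chi_j\|_{L^3}\|\omega\|_{L^6}
\|D\Theta\|_{L^2(\operatorname{supp}\nabla\chi_j)}\to0 .
\]
Lemma \ref{lem:conc} now shows that $E(u^t)\ge lm-o(1)=E(u)-o(1)$ for each
fixed $t$, uniformly in $\omega$. Taking both signs of $t$ and letting
$t\to0$, we conclude that $\la w,\mathsf G\omega\ra_{L^2}\to0$ uniformly
in $\omega$. This completes the construction.

\end{document}
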